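\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,esint}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\med}{med}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1. #2.} }

\title[Diffeomorphic approximation in dimension three]{Diffeomorphic approximation of Lipschitz and Sobolev homeomorphisms in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

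\begin{abstract}
Let $\Omega\subset\R^3$ be a domain and let $f$ be an $L$-Lipschitz homeomorphism of $\Omega$. Then on every relatively compact open set $f$ is a uniform limit of diffeomorphisms whose derivatives are bounded by $CL$, where $C$ is an absolute constant. This is the case $p=\infty$ of the Ball--Evans problem in dimension three. More generally, every $W^{1,3}$ homeomorphism is a limit of diffeomorphisms whose derivatives obey the same pointwise bound as those of a mollification. For maps of finite distortion the derivatives converge in every rearrangement invariant space with absolutely continuous norm that contains $Df$.
\end{abstract}

\maketitle

\section{Introduction and main results}

A deformation of an elastic body that neither breaks it nor makes it interpenetrate is a homeomorphism $f\colon\Omega\to f(\Omega)$, and its stored energy is determined by $Df$. For both analysis and computation one would like to replace $f$ by a diffeomorphism without losing control of the derivative. Convolution controls the derivative but does not keep the map injective. The theorems of Moise and Bing \cite{Moise,Bing} keep it injective but say nothing about the derivative. The Ball--Evans problem \cite{Ball,Ball2} asks whether one can have both; see \cite{Hencl} for a survey.

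In the plane, approximation in $W^{1,p}$ was proved by Iwaniec, Kovalev and Onninen \cite{IKO} for $1<p<\infty$ and by Hencl and Pratelli \cite{HP} for $p=1$. Daneri and Pratelli \cite{DP} treated bi-Lipschitz maps and Campbell \cite{C} treated Orlicz--Sobolev spaces. Campbell, Greco, Schiattarella and Soudsk\'y \cite{CGSS} reached rearrangement invariant (r.i.) spaces with the Lebesgue point property. Their main tool is an $L^\infty$ estimate: the image of a cell of a grid can be parametrised with a derivative bounded in terms of the lengths of the images of its edges. In dimensions $n\geq4$ approximation fails for $p<[n/2]$, see \cite{HV,CHT}.

In dimension three, piecewise affine homeomorphisms were smoothed by Campbell, D'Onofrio and V\'itek \cite{CDV}, and two recent preprints of OpenAI \cite{O1,O2} establish approximation in $W^{1,p}$ for every finite $p$. Those statements give no bound on the supremum of the derivatives, even if $f$ is Lipschitz, and they do not cover other norms. The planar estimate does not carry over directly, since the length of an unknotted curve in $\R^3$ does not bound the area of its embedded spanning disks \cite{HLT}. We show that an estimate of this kind does hold after the embedding has been changed by moves that do not lengthen the edges. Our first result is the following.

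\begin{thm}\label{lip}
There is an absolute constant $C$ with the following property. Let $\Omega\subset\R^3$ be a domain, let $f\in W^{1,\infty}(\Omega,\R^3)$ be a homeomorphism onto its image, and let $G\Subset\Omega$ be open. Then there are $C^\infty$ diffeomorphisms $f_k\colon G\to f_k(G)$ such that
\[
f_k\to f\ \text{uniformly on }G\qquad\text{and}\qquad \|Df_k\|_{L^\infty(G)}\leq C\|Df\|_{L^\infty(\Omega)}.
\]
If $\Omega$ is a bounded Lipschitz domain, one may take $G=\Omega$.
\end{thm}

Thus $f_k\to f$ weakly-$*$ in $W^{1,\infty}$. Convergence in norm is impossible unless $f$ is $C^1$. For absolutely continuous norms we do obtain norm convergence. Recall that $f$ has \emph{finite distortion} if $Df=0$ a.e.\ on $\{J_f=0\}$. This holds under the usual assumption of elasticity that $J_f>0$ a.e.

\begin{thm}\label{ri}
Let $\Omega\subset\R^3$ be a bounded domain and let $X(\Omega)$ be an r.i.\ Banach function space with absolutely continuous norm. Let $f\in W^{1,3}_{\loc}(\Omega,\R^3)$ be a homeomorphism of finite distortion with $|Df|\in X(\Omega)$, and let $G\Subset\Omega$ be open. Then there are $C^\infty$ diffeomorphisms $f_k\colon G\to f_k(G)$ such that
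\[
f_k\to f\ \text{locally uniformly in }G\qquad\text{and}\qquad \|(Df_k-Df)\chi_G\|_{X(\Omega)}\to0.
\]
If $\Omega$ is a Lipschitz domain, one may take $G=\Omega$.
\end{thm}

Both theorems follow from a pointwise statement.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $f\in W^{1,3}_{\loc}(\Omega,\R^3)$ be a homeomorphism onto its image, let $G\Subset\Omega$ be open and let $0<\eps<\dist(G,\partial\Omega)$. Then there are a $C^\infty$ diffeomorphism $F\colon G\to F(G)$ and a $\frac12$-Lipschitz function $\varrho\colon G\to(0,\eps)$ such that $\|F-f\|_{L^\infty(G)}<\eps$,
\begin{equation}\label{point}
|DF(x)|\leq C\fint_{B(x,\varrho(x))}|Df|\qquad\text{for all }x\in G,
\end{equation}
and
\begin{equation}\label{meas}
\big|\{x\in G: J_f(x)\neq0,\ |DF(x)-Df(x)|>\eps\}\big|<\eps.
\end{equation}
\end{thm}

\begin{remark}
Nothing is assumed about $f^{-1}$, and no Lebesgue point property is needed. Theorem~\ref{ri} applies, for example, to the Lorentz spaces $L^{3,1}$ and $L^{p,q}$ with $3<p<\infty$, $1\leq q<\infty$, and to the Orlicz spaces contained in $L^3$ that satisfy the $\Delta_2$-condition. Moreover, \eqref{point} bounds $|DF|$ by the maximal function of $|Df|$, so it can also be used in weighted and variable exponent spaces.
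\end{remark}

\begin{remark}
On the set where $Df$ has rank one or two we prove the bound \eqref{point}, but we do not prove convergence of the derivatives. We do not prescribe the image of $F$, and we do not treat exponents below $3$. So our theorems do not contain those of \cite{O1,O2}.
\end{remark}

\subsection{A brief description of the proof of Theorem~\ref{main}}

We follow the general plan of \cite{O2}, from which we take three ideas. The map is made affine over most of the target. A Lipschitz map obtained from a convex potential then flattens the rest of the target. There only two coordinates have to be controlled, by rearranging their level surfaces, and the remaining derivatives are suppressed by a collapse of the target. We use no result of \cite{O1,O2}.

The new ingredient is Theorem~\ref{ext}. It concerns a piecewise linear embedding of a triangulated region, cut by planes parallel to the coordinate planes. We simplify the intersections by compressions, as in normal surface theory \cite{Haken}, and by a move in which two crossing planes exchange a pair of disks. Like the exchange moves of \cite{Dyn}, these moves are not local but they are monotone: no edge gains an intersection point. In a minimal position the planes cut each tetrahedron in disks, any two of which meet in at most one arc. Such a system can be redrawn explicitly, with a spacing determined by the number of disks. This gives an $L^\infty$ bound in terms of the lengths of edges alone.

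We use Theorem~\ref{ext} twice. The first use makes the map affine near a point of differentiability. It is essential here that the constant does not depend on how close the differential is to being singular. Lemma~\ref{quant} then moves the affine regions so that they contain a full lattice of cubes, and the second use treats the complement of these cubes. Lemma~\ref{smooth} turns the resulting piecewise linear map into a diffeomorphism.

\section{Preliminaries}

The letters $C$ and $c$ denote positive absolute constants. Cubes are closed and parallel to the axes, $Q(y,r)$ has centre $y$ and side $2r$, and $tQ(y,r)=Q(y,tr)$. We write $E^\circ$ for the interior of $E$ and PL for piecewise linear. By $\len g(e)$ we mean the length of the path $g|_e$. A \emph{homothety} is a map $y\mapsto ty+b$ with $t>0$. A triangulation is \emph{fat} if each tetrahedron $\sigma$ contains a ball of radius $c\diam\sigma$.

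\subsection{Sobolev homeomorphisms and rearrangement invariant spaces}

A homeomorphism $f\in W^{1,3}_{\loc}(\Omega,\R^3)$ is differentiable a.e.\ and maps null sets to null sets. Consequently a.e.\ point of $f(\Omega)$ is the image of a point at which $f$ has an invertible differential, and $\int_E|J_f|=|f(E)|$. Homeomorphisms with a common bound on $\int|Df|^3$ are locally equicontinuous. For these facts see \cite{HK}.

For r.i.\ spaces we refer to \cite{BS}. The norm of $X$ is \emph{absolutely continuous} if $\|h\chi_E\|_X\to0$ as $|E|\to0$ for every $h\in X$. Let $\varrho$ be as in Theorem~\ref{main}. If $y\in B(x,\varrho(x))\cap B(x',\varrho(x'))$, then $\varrho(x)\leq3\varrho(x')$. By Fubini's theorem, averaging over the balls $B(x,\varrho(x))$ is therefore bounded on $L^1$. It is clearly bounded on $L^\infty$, so Calder\'on's interpolation theorem \cite[Chapter~3]{BS} gives
\begin{equation}\label{aver}
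\Big\|\chi_G\fint_{B(\cdot,\varrho(\cdot))}|h|\Big\|_{X(\Omega)}\leq C\|h\|_{X(\Omega)}
\end{equation}
for every r.i.\ space $X$.

\subsection{Topological approximation and smoothing}

We use general position, collars and coning as in \cite{RS}, together with three classical theorems.

\begin{enumerate}[(T1)]
\item \cite{Moise,Bing,Ham} An embedding of an open subset of $\R^3$ into $\R^3$ can be approximated by a PL embedding within any positive continuous tolerance. It need not be changed on a closed set near which it is already PL.
\item (Alexander, see \cite{Moise}.) A PL sphere in $\R^3$ bounds a PL ball. Hence a PL embedding of the boundary of a PL ball extends over the ball. The corresponding statement for smooth embeddings of a neighbourhood of a round sphere also holds, by \cite{Smale}.
\item \cite[Theorem~5.1]{EK} Let $U\subset\R^3$ be bounded and open and let $\tau>0$. There is $\delta>0$ such that the following holds for every embedding $g\colon U\to\R^3$ with $|g-\id|<\delta$ and every $E\subset U$ with $\dist(E,\partial U)>2\tau$. There is an embedding within $\tau$ of the identity that equals the identity near $E$ and equals $g$ outside the $\tau$-neighbourhood of $E$.
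\end{enumerate}

In (T3) the number $\delta$ is independent of $E$ because $E$ can be enlarged to a union of cubes of a fixed fine grid. If $g$ is PL, the new embedding can be taken PL by (T1).

\begin{lemma}\label{tame}
Let $g$ be an embedding of an open set $U\subset\R^3$ into $\R^3$ which is absolutely continuous on finitely many edges $e\subset U$ of a triangulation. Then $g$ is a uniform limit of PL embeddings $H$ with $\len H(e)\leq3\len g(e)$ for each of these edges.
\end{lemma}

\begin{proof}
Consider three families of coordinate planes with spacing $\eta$. By the area formula and the convergence in mean of translated Riemann sums, for small $\eta$ we can translate the families so that each $g(e)$ meets the planes in at most $2\eta^{-1}\len g(e)$ points. We can also arrange that each such point is interior to the edge, lies in only one plane, and is a point where the curve crosses that plane. We first find a PL approximation with no more intersection points.

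By (T1) we may assume that $g$ is PL away from the preimages of these points, without creating new intersections. Let $x\in e$ be such a preimage, let $S$ be the preimage of a small disk about $g(x)$ in the plane, and let $L$ be the line containing $e$. Take a much smaller PL sphere $\Sigma$ about $x$ that is transverse to $S$ and meets $L$ in two points $x^\pm$.

A circle of $\Sigma\cap S$ that does not enclose $x$ in $S$ has linking number zero with $L$, so it does not separate $x^+$ from $x^-$ in $\Sigma$. We remove such circles by surgery along innermost disks of $S$, each time keeping the sphere that contains $x^\pm$. The remaining circles link $L$, so they all separate $x^+$ from $x^-$. If there are several, replace the annulus of $\Sigma$ between the first and the last by the annulus of $S$ between them. In either case we have a small PL sphere meeting $L$ only in $x^\pm$. It contains an arc from $x^+$ to $x^-$ which, after a slight push, meets $S$ once and avoids $x$.

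The segment $[x^-,x^+]$ is unknotted in the ball bounded by this sphere, since a trivial knot has only trivial summands. So a PL homeomorphism with small support carries the segment onto our arc, and we precompose $g$ with it. The point at which the map is not PL is now off the edges, and we remove it by (T2).

Let $H'$ be the PL embedding so obtained. Compose it with a product of three increasing PL functions, each within $\eta$ of the identity, that stretch a very thin band about each plane to width almost $\eta$ and have very small slope elsewhere. The length of the image of $e$ is then at most $\eta$ times the number of crossings, plus an arbitrarily small error.
\end{proof}

We shall repeatedly use a \emph{contraction} of a ball or cube $B$. This is a $C$-Lipschitz homeomorphism, smooth or PL as required, that is the identity outside $2B$ and a homothety of arbitrarily small ratio on $B$. The next lemma is a variant of the theorem of \cite{CDV}. We include a proof because we need an absolute constant.

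\begin{lemma}\label{smooth}
Let $H$ be a PL embedding of a neighbourhood of $\overline G$, where $G\subset\R^3$ is bounded and open, and let $\delta>0$. There is a smooth embedding $F$ of $G$ such that $|F-H|<\delta$, $|\{F\neq H\}|<\delta$ and $|DF(x)|\leq C\|DH\|_{L^\infty(B(x,\delta))}$.
\end{lemma}

\begin{proof}
Take a triangulation on whose simplices $H$ is affine, and small disjoint balls about its vertices. Let $H_r$ be the convolution of $H$ with a radial kernel of much smaller radius $r$. It equals $H$ away from the triangles. Near the interior of a triangle it is a diffeomorphism, because the determinant is affine on the rank-one segment joining the two values of $DH$.

Near an edge, in suitable orthonormal coordinates, $H_r(x',t)=(h(x'),at+b(x'))$. Here $x'\in\R^2$, and $h$ is a planar diffeomorphism outside a disk of radius $O(r)$. Redefine $h$ in this disk so that it becomes a diffeomorphism. Then compose it with a contraction of a disk of radius $O(r)$ containing the image of the altered part. This suppresses the uncontrolled derivative and multiplies the remaining derivatives by at most $C$.

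For small $r$ we now have a smooth embedding outside the balls about the vertices. Extend it over these balls by (T2), and compose with contractions of small balls containing their images.
\end{proof}

\subsection{Lipschitz homeomorphisms of the target}

\begin{lemma}\label{expand}
Let $Q\subset\R^d$, $d=2,3$, be a cube, let $P$ be a union of at most six hyperplanes and let $0<\theta<1$. There is a $C$-Lipschitz PL homeomorphism $\rho$ of $Q$, equal to the identity on $\partial Q$, such that $\rho^{-1}$ is a homothety on $(1-\theta)Q$ whose image misses $P$.
\end{lemma}

\begin{proof}
The cube $\frac12Q$ contains a cube $Q'$ that misses $P$ and has $\diam Q'\geq c\diam Q$. Map $Q'$ onto $(1-\theta)Q$ by a homothety. Triangulate the $2d$ frusta between $Q'$ and $\partial Q$ in the same way as those between $(1-\theta)Q$ and $\partial Q$, and extend simplicially. The simplices in the source are fat.
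\end{proof}

The idea of obtaining the next map from a convex potential is due to \cite{O2}.

\begin{lemma}\label{quant}
Let $Y\subset\R^3$ be a cube of side at least $1$ and let $0<\theta<\frac1{10}$. There is $\mu>0$ with the following property. For every compact set $Z$ with $|Z|<\mu$ there are a $C$-Lipschitz PL homeomorphism $\Theta$ of $\R^3$ and a partition of $Y$ into congruent cubes $Q$ such that
\begin{enumerate}[\upshape(i)]
\item $|\Theta^{-1}-\id|<\theta$ on $Y$;
\item on each $(1-\theta)Q$ the map $\Theta^{-1}$ is a homothety whose image misses $Z$;
\item for all but a proportion $\theta$ of the cubes, its ratio differs from $1$ by at most $2\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O\supset Z$ be bounded and open with $|O|<\mu$. Put $E=\R^3\setminus O$, $q(x)=|x|^2/2$ and $M=1+\theta/2$.

\step1{Two envelopes}
Let $\mathcal A$ be the class of convex functions $u\geq q$ that equal $q$ outside a compact set and have the following property: a.e.\ on $E\cap\{u>q\}$ the Alexandrov Hessian of $u$ has an eigenvalue at least $M$. Clearly $q\in\mathcal A$.

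For $u\in\mathcal A$ let $\mathcal Eu$ be the largest convex function that does not exceed $u$ on $E$. Then $\mathcal Eu\geq u$, with equality on $E$. Hence $D^2\mathcal Eu\geq D^2u$ a.e.\ on $E$, and $\mathcal Eu\in\mathcal A$.

Next let $v$ be the convex envelope of $Mq-u$ and put $\mathcal Su=Mq-v\geq u$. The inequality $w(x+h)+w(x-h)-2w(x)\leq M|h|^2$ passes from $w=Mq-u$ to its convex envelope, as one sees by translating convex combinations. So $\mathcal Su$ is convex. It equals $q$ outside a compact set because $M>1$. A.e.\ on $\{\mathcal Su=u\}$ we have $D^2\mathcal Su\geq D^2u$. Through every other point there is a segment on which $v$ is affine, and along it the second derivative of $\mathcal Su$ is $M$. Thus $\mathcal Su\in\mathcal A$.

\step2{A uniform bound}
We slide paraboloids as in \cite{Savin}. Let $u\in\mathcal A$ and suppose that $m=\max(u-q)>0$ is attained at $x_0$. Put $b=\theta/4$. For $|z-x_0|^2<m/b$ let $x$ maximise $u(x)-q(x)-b|x-z|^2/2$. Then $u(x)>q(x)$, and $u$ is touched from above at $x$ by a paraboloid with Hessian $(1+b)I$. Since $1+b<M$, almost all such contact points lie in $O$.

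The function $u$ is convex, so it is differentiable at the contact points and $\nabla u$ is $C$-Lipschitz on the set of these points. Also $z=x-(\nabla u(x)-x)/b$. Comparing volumes gives $(m/b)^{3/2}\leq Cb^{-3}\mu$. Hence $q\leq u\leq q+m_0$ for all $u\in\mathcal A$, where $m_0$ is as small as we wish if $\mu$ is small.

\step3{A PL map}
Apply $\mathcal E$ and $\mathcal S$ alternately, starting from $q$. The iterates increase locally uniformly to a convex function $u$ such that $Mq-u$ is convex. Its Legendre transform $u^*$ satisfies $q-m_0\leq u^*\leq q$, and $u^*-q/M$ is convex. For an iterate produced by $\mathcal E$, the supremum defining the Legendre transform is attained in $E$. Passing to the limit, we find that $u^*$ has at every $y$ a subgradient $x(y)\in E$.

Put $a=1/(1+\theta)<1/M$, so that $u^*-aq$ is uniformly convex. Let $\{y_j\}$ be a fine finite net of $2Y$, let $l_j$ be the supporting affine function of $u^*-aq$ at $y_j$ with gradient $x(y_j)-ay_j$, and set $w=aq+\max_jl_j$. By uniform convexity, the part of $2Y$ where $l_j$ is maximal is as close to $y_j$ as we wish when the net is fine. In its interior
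\[
\nabla w(y)=x(y_j)+a(y-y_j),
\]
so $\nabla w$ stays a positive distance from $Z$. Perturb the $l_j$ slightly so that at most four of them are maximal at any point. Then the set $P$ on which $w$ is not differentiable is a finite union of planar convex faces, at most six of which pass through any point.

The map $T=(\partial w)^{-1}$ is single-valued, PL, monotone and $(1+\theta)$-Lipschitz. The point $T(z)$ minimises $w(y)-z\cdot y$, and $w$ is uniformly close to $q$ on $2Y$. So $|T-\id|<\theta/4$ on $\frac32Y$ if $\mu$ is small.

Partition $Y$ into cubes of diameter less than $\theta/4$, so small that each meets at most six faces of $P$ and at most a proportion $\theta$ of them meet $P$. Define $\rho$ by Lemma~\ref{expand} on the cubes that meet $P$, and as the identity elsewhere. For $\kappa>0$ the map $T+\kappa\id$ is a PL homeomorphism. For small $\kappa$ the map $\Theta=\rho\circ(T+\kappa\id)$ satisfies (i)--(iii).
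\end{proof}

\subsection{The extension theorem}

\begin{definition}\label{frame}
A \emph{frame} consists of a cube $Y$ partitioned into congruent cubes $Q$, numbers $0<\lambda<\lambda'<1$, and the following data.

For $a=1,2,3$ we are given a finite union $I_a$ of closed intervals. It lies in the projection of $\bigcup\lambda Q$ to the $a$-th axis and has an interval in the projection of each $\lambda Q$. The three \emph{tubes} are the sets
\[
T_a=\{y: y_b\in I_b\text{ for both }b\neq a\}.
\]
A \emph{staircase map} is a map $\phi(y)=(\phi_1(y_1),\phi_2(y_2),\phi_3(y_3))$ with $\phi_a'=\chi_{I_a}$.

For each $Q$ we are given a \emph{block}. This is a compact polyhedron $B\subset Q^\circ$ with $\lambda'Q\subset B^\circ$ such that
\begin{enumerate}[(B1)]
\item $B$ contains the segment from each of its points to the nearest point of $\lambda'Q$;
\item over each face of $\lambda Q$ the boundary of $B$ is flat and parallel to that face.
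\end{enumerate}
We write $W$ for $Y^\circ$ minus the blocks. A \emph{thinning} replaces each $I_a$ by a smaller finite union of intervals. The measure removed in a thinning can always be taken as small as we wish.
\end{definition}

\begin{lemma}\label{clear}
Let a frame be given and let $\Gamma\subset\overline W$ be a finite union of segments. There are a thinning and a $C$-Lipschitz PL homeomorphism $\rho$, arbitrarily close to the identity, such that $\rho(\Gamma)$ misses the thinned tubes. The map $\rho$ preserves $Y$ and each block. It is the identity on the cubes $\lambda'Q$ and outside a small neighbourhood of $Y$. If $\Gamma$ misses the blocks, $\rho$ can be taken to be the identity on them.
\end{lemma}

\begin{proof}
The three tubes meet only inside the cubes $\lambda Q$, so we may treat them separately. Consider $T_3$ and project $\Gamma$ to the first two coordinates. Apart from finitely many points, the projection is locally a single segment. Thin $I_1$ and $I_2$ so that they avoid the coordinates of these points. After a further thinning, $I_1\times I_2$ is a union of small grid squares, each of which meets the projection within one line.

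Apply Lemma~\ref{expand}, with small $\theta$, in each square, and thin once more so that only the inner squares remain. The part of $\overline W$ over a square is a union of prisms. On each prism let $\rho$ be the product of the planar map with the identity, and extend by coning over small pyramids attached to its ends. If $\Gamma$ misses the blocks, shorten the prisms slightly at the blocks first. The map preserves $y_3$ and the column over each square. So it preserves $Y$ and, by (B2), the blocks.
\end{proof}

\begin{thm}\label{ext}
Let a frame be given. Let $K$ be a finite fat complex in $\R^3$ and let $H\colon|K|\to\R^3$ be a PL embedding. Assume that the preimage of the union of the blocks is a subcomplex $K_0$, on whose simplices $H$ is affine. Let some tetrahedra not in $K_0$ be called \emph{active}, and assume that the image of each active tetrahedron lies in $Y^\circ$ and meets at most one of $T_1,T_2,T_3$.

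Then there are a thinning with staircase map $\phi$, a map $\rho$ as in Lemma~\ref{clear}, and a PL embedding $\tilde H$ of $|K|$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item $\tilde H=\rho\circ H$ on $K_0$.
\item On every active tetrahedron $\sigma$,
\begin{equation}\label{key}
|D(\phi\circ\tilde H)|\leq\frac C{\diam\sigma}\sum_{e\subset\sigma}\len H(e),
\end{equation}
where the sum is over the edges of $\sigma$.
\item For every edge $e$, the length of $\phi\circ\tilde H$ on $e\cap\tilde H^{-1}(Y)$ is at most $C\len H(e)$.
\item There is a finite union of segments $\Gamma\subset\phi(\overline W)$ such that for every simplex $\sigma$
\[
\tilde H(\sigma)\setminus Y=\rho H(\sigma)\setminus Y,\qquad \phi(\tilde H(\sigma)\cap Y)\subset\phi(\rho H(\sigma)\cap Y)\cup\Gamma.
\]
\end{enumerate}
\end{thm}

\begin{proof}
\step1{Bands and walls}
Triangulate $\overline W$ so that its intersections with the images of the simplices are subcomplexes, and apply Lemma~\ref{clear} to the edges of this triangulation, using the full prisms. Replace $H$ by $\rho\circ H$. This multiplies lengths by at most $C$. The images of the triangles on the boundaries of the blocks remain planar. Inside the tubes $\rho^{-1}$ is affine on each prism, so in $\overline W$ the images of the triangles meet the tubes in complete flat cross-sections.

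Thin again, so that no vertex of the resulting polyhedra in $\overline W$ has its $a$-th coordinate in $I_a$, and so that all components of $I_1,I_2,I_3$ have the same length $\eta$. We call these components \emph{bands}. In $\overline W$ the images of the simplices are now compatibly PL products over each band, and over each product of two bands.

From now on we identify the simplices with their images. The planes through the midpoints of the bands are called \emph{walls}. They divide space into \emph{boxes}, whose faces and edges we call \emph{rectangles} and \emph{segments}. All vertices of boxes lie in the blocks. Every component of the intersection of a block with a closed box contains a vertex of that box, by (B1). If an edge $e$ meets the walls $n(e)$ times in $\overline W$, then
\begin{equation}\label{count}
\eta\,n(e)\leq C\len H(e).
\end{equation}

We keep $K$ fixed and move the walls. A \emph{position} is the image of the system of walls under a PL homeomorphism compactly supported in $W$, provided that it is transverse to the simplices in $\overline W$. A point where a segment meets a triangle is a \emph{crossing}. A position is \emph{admissible} if each edge $e$ meets the walls at most $n(e)$ times in $\overline W$ and each crossing is an initial crossing of the same segment. Its \emph{complexity} is the number of crossings, followed in lexicographic order by the total number of components of the intersections of triangles with rectangles, both counted in $\overline W$. An admissible position of least complexity is called \emph{minimal}.

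In an admissible position an active tetrahedron meets segments of only one direction. Hence the pieces of walls in it can be coloured red and blue so that pieces of the same colour are disjoint.

\step2{Two moves}
Let $D\subset W$ be a disk that is properly embedded in a box and misses all triangles of $K$.

\smallskip
\emph{Compression.} Suppose that $\partial D$ lies in the interior of a rectangle, where it bounds a disk $A$. Replace $A$ by $D$.

\smallskip
\emph{Exchange.} Suppose that $\partial D$ consists of two arcs in adjacent rectangles, and that they meet the edges of the box only at their common ends $p,q$. Together with the subsegment $pq$ they bound disks $A$ and $A'$ in the two walls. Cut and reconnect the walls along $pq$ as follows. The first wall, arriving at $pq$ from outside the box, runs over $A'$ and then over a copy of $D$, and there rejoins its old position. The second wall runs over $A$ and then over another copy of $D$. The walls are separated slightly along $pq$, and the two copies of $D$ cross in one arc from $p$ to $q$.

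\smallskip
In both cases $D$ cuts off from the box a ball $U$ that contains no vertex of the box. In coordinates where the walls are planes, $U$ lies in the convex hull of $D$, so $U\subset Y^\circ$. Also $U$ misses the blocks, because each component of a block in the box misses $D$ and contains a vertex.

The new walls are isotopic to the old ones in a neighbourhood of $U$. For a compression this is clear. For an exchange, regard $U$ as a family of triangles, parametrised by $pq$, with sides in $A$, $A'$ and $D$. Shrinking each triangle to its vertex on $pq$ restores the old walls. So each move yields a position.

A compression erases the traces of the triangles in $A$. An exchange leaves the traces of the walls on the triangles as they were, except that the crossings on $pq$ are resolved. So both moves preserve admissibility. A compression lowers the complexity if $A$ meets a triangle, and an exchange lowers it if $pq$ meets a triangle. Otherwise the complexity is unchanged, and we call the move \emph{neutral}. In a minimal position all moves are neutral.

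We shall use the following observation. Suppose that a system of red and blue curves on a disk, with curves of the same colour disjoint, contains a closed curve or two arcs that cross twice. Among the subdisks bounded by a closed curve or by two subarcs, take one that is minimal under inclusion. No curve enters it, since that would produce a smaller one. If the curves are traces of walls, a parallel copy of this subdisk, placed just outside the ball that it cuts off, is a disk $D$ for one of the moves.

\step3{The structure of a minimal position}
We claim that in a minimal position every active tetrahedron $\sigma$ has the following properties.
\begin{enumerate}[(a)]
\item The walls meet each face of $\sigma$ in arcs, any two of which cross at most once.
\item Each component of the intersection of a wall with $\sigma$ is a disk.
\item Two such disks are disjoint or meet in one arc.
\end{enumerate}

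For a face in $K_0$, (a) holds because the face is planar. For any other face, a failure of (a) gives, by the observation, a move that is not neutral.

Suppose that (b) fails. Then some component $\Delta$ has an \emph{inner} boundary curve $\gamma$, meaning that near $\gamma$ it lies outside the disk bounded by $\gamma$ in its wall. A neutral move does not change the curves on $\partial\sigma$. It replaces disks of walls by other disks whose boundaries miss $\partial\sigma$. So $\gamma$ remains inner, although it may pass to another wall.

Take parallel copies of $\gamma$ on both sides of it in $\partial\sigma$, and span them by disjoint disks $E^\pm$ properly embedded in $\sigma$ and transverse to the walls. If $E^+\cup E^-$ contains a closed trace of a wall, the observation gives a move with $D\subset\sigma^\circ\setminus(E^+\cup E^-)$. It is neutral, and it lowers the complexity computed for $E^\pm$ in place of the triangles. After finitely many moves no closed traces remain. The wall containing $\gamma$ misses $\partial E^\pm$, so now it misses $E^\pm$. Its component at $\gamma$ thus lies between $E^+$ and $E^-$, and has $\gamma$ as its only boundary curve. This contradicts the fact that $\gamma$ is inner, and proves (b).

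Two walls meet in a line, so two of the disks cannot meet in a circle. Suppose that a red and a blue disk meet in two arcs. A system of disjoint disks in a ball, or of disjoint arcs in a disk, has a dual tree. We use twice the fact that a map of trees which sends edges to edges and identifies two edges also identifies two adjacent edges.

First apply this to the tree of the blue disk and the tree of the red disks in $\sigma$. We find a ball $\sigma'$ of $\sigma$ cut along the red disks, and in it a blue subdisk with two boundary arcs on the same red disk. Next apply it to the tree of this red disk and the tree of the blue subdisks in $\sigma'$. We find a ball $\sigma''$ of $\sigma$ cut along all the walls, whose boundary contains a red and a blue disk with two arcs in common.

Choose interior points $p,q$ of these two arcs, and join them in each of the two disks. The resulting closed curve bounds a disk $D$ properly embedded in $\sigma''$, and $D$ defines an exchange. The points $p,q$ lie in different components of the intersection of their segment with $\sigma$, so $pq$ meets $\partial\sigma$. The exchange is not neutral. This proves (c).

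\step4{Parametrisation}
Fix a minimal position. Give its walls collars of parameter width $\eta$ that are compatible with each other and with the simplices, and that agree with the original bands near $\partial W$. By uniqueness of collars, a PL homeomorphism compactly supported in $W$ carries these collars, with their parameters, back to the original bands. Let $H'$ be its composition with $H$. We shall put $\tilde H=H'\circ\psi$, where $\psi$ is a PL homeomorphism that preserves every simplex and is the identity on $K_0$.

For any such $\psi$, (i) holds, and (iii) follows from admissibility and \eqref{count}. The map $\phi$ sends the part of $\overline W$ outside the tubes into a finite union of segments $\Gamma$. A simplex meets the thickening of a segment only if it did so initially, and then its initial image under $\phi$ contained the whole square corresponding to that segment. This gives (iv).

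To obtain \eqref{key} we define $\psi$ on the edges, triangles and interiors of the active tetrahedra, in this order. We then extend it to the other simplices by coning. On simplices of $K_0$ the analogue of \eqref{key} holds already, because they are fat and the given $H$ is affine on them.

Let $\sigma$ be the simplex under consideration. Let $\Delta_1,\dots,\Delta_N$ be the components of its intersections with the walls, which we call \emph{leaves}. If $N=0$, any extension of $\psi$ will do. By (a) every leaf meets an edge, so
\begin{equation}\label{N}
N\eta\leq C\sum_{e\subset\sigma}\len H(e).
\end{equation}
Fix a vertex $v$ of $\sigma$, and call the side of a leaf that does not contain $v$ its \emph{far side}. Number the leaves so that $i\leq j$ whenever the far side of $\Delta_i$ is contained in that of $\Delta_j$. Let $h_j\colon\sigma\to[0,\eta]$ vanish at $v$, increase with the collar parameter across the collar of $\Delta_j$, and be constant on each side of this collar. Then
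\begin{equation}\label{sum}
\phi\circ H'=\phi(H'(v))+\sum_jh_j\nu_j,
\end{equation}
where each $\nu_j$ is plus or minus a coordinate vector.

If $\sigma$ is an edge, choose $\psi$ so that the functions $h_j\circ\psi$ increase linearly on disjoint intervals of length $\diam\sigma/(2N)$. Otherwise $\psi$ is already defined on $\partial\sigma$. Identify the region between $\partial\sigma$ and its concentric copy of half the size with $\partial\sigma\times[0,3N\eta]$. We use a PL map that is $C$-bi-Lipschitz once the last factor is rescaled to length $\diam\sigma$. Put
\[
\tilde h_j(x,t)=\min\big\{h_j(\psi(x)),\,(2j\eta-t)_+\big\},
\]
and let $\tilde h_j=0$ on the rest of $\sigma$. The new $j$-th leaf $\{\tilde h_j=\eta/2\}$ is a cylinder over the boundary of the old one, closed by a lid which is a copy of the far side in $\partial\sigma$. The lids lie at different depths.

Disjoint leaves remain disjoint, by the choice of numbering. Suppose that $\Delta_i$ and $\Delta_j$ cross, with $i<j$. By (a) and (c), the part of $\partial\Delta_j$ on the far side of $\Delta_i$ is one point if $\dim\sigma=2$ and one arc if $\dim\sigma=3$. So the new leaves also meet in one point or one arc.

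The two systems of collared leaves therefore have the same boundaries and the same intersections. It follows that $\psi$ extends over $\sigma$ with $h_j\circ\psi=\tilde h_j$ for all $j$. Indeed, in a tetrahedron we extend first over the intersections of two collars, which in both systems are products of the parameter square with an interval. We extend next over the remaining pieces of the collars, which are products of the parameter interval with a disk, by Alexander's trick. What is left is a union of balls, over which we extend by coning. A triangle is treated in the same way, with all fibres one dimension lower.

At almost every point at most two of the functions $\tilde h_j$ have nonzero gradient. By \eqref{sum},
\[
\|D(\phi\circ H'\circ\psi)\|_{L^\infty(\sigma)}\leq C\|D(\phi\circ H'\circ\psi)\|_{L^\infty(\partial\sigma)}+\frac{CN\eta}{\diam\sigma}.
\]
Induction on the dimension and \eqref{N} give \eqref{key}.
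\end{proof}

\subsection{Preliminary results on grids}

Let $s\colon\R^3\to(0,\infty)$ be $\frac1{50}$-Lipschitz and bounded above and away from zero. Take the maximal dyadic cubes whose side does not exceed the minimum of $s$ on them. The sides of adjacent cubes differ by a factor of at most two. Triangulate the smallest faces, and then the cubes, by coning from their centres. We obtain a fat triangulation $K(s)$ in which the tetrahedra at $x$ have diameter between $cs(x)$ and $\sqrt3\,s(x)$. We write
\[
m_k(x)=\fint_{B(x,ks(x))}|Df|.
\]
The next lemma is the spatial form of the choice of grid in \cite{HP,CGSS}.

\begin{lemma}\label{grid}
Let $f\in W^{1,1}_{\loc}(\Omega,\R^3)$ be continuous. Let $K$ be a finite subcomplex of $K(s)$ with $B(x,3s(x))\Subset\Omega$ for $x\in|K|$, and call some of its vertices free. There is a $2$-bi-Lipschitz homeomorphism $\Psi$, affine on simplices and fixing all other vertices, with $|\Psi(x)-x|\leq s(x)/10$ and the following property. On every edge $e$ of $K$ with free ends, $f\circ\Psi$ is absolutely continuous and
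\[
\len f\Psi(e)\leq Cs(x)m_3(x)
\]
for all $x$ in the tetrahedra of $K$ containing $e$.
\end{lemma}

\begin{proof}
Move the free vertices $v$ independently and uniformly in the balls $B(v,cs(v))$. By Fubini's theorem, absolute continuity holds almost surely and the expected length of each edge satisfies the bound. Now fix the vertices one at a time. Each lies on a bounded number of edges. By Chebyshev's inequality it can be placed so that the conditional expectations of their lengths grow by a factor of at most $C$. Each edge is affected twice.
\end{proof}

\begin{lemma}\label{cut}
Let $0<\lambda<\lambda'<\lambda''<1$, let $Q$ be a cube and let $A$ be an affine bijection. Suppose that $s$ is constant and sufficiently small near $A^{-1}(\lambda''Q)$. Then $K(s)$ can be changed inside $A^{-1}(\lambda''Q\setminus\lambda'Q)$ to a fat triangulation in which some subcomplex is mapped by $A$ onto a block $B\subset\lambda''Q$.
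\end{lemma}

\begin{proof}
Let $B_0\Subset(\lambda''Q)^\circ$ be a closed metric neighbourhood of $\lambda'Q$. Its boundary is $C^{1,1}$ and is flat over the faces of $\lambda'Q$. Let $d$ be the signed distance from $A^{-1}(\partial B_0)$, negative inside. Move the vertices near this surface by a small multiple of $s$, so that $|d|\geq cs$ at all vertices, and let $\tilde d$ be the piecewise affine interpolant of $d$.

Cut the simplices along $\{\tilde d=0\}$ and triangulate the pieces without new vertices. The edges are cut in ratios bounded above and below, so the result is fat. Put $B=A(\{\tilde d\leq0\})$. Where $d$ is affine we have $\tilde d=d$, which gives (B2). Near the surface, $\nabla\tilde d\to\nabla d$ uniformly as $s\to0$. Hence $\tilde d\circ A^{-1}$ decreases there along the inner normals of $\partial B_0$, which gives (B1).
\end{proof}

The required smallness of $s$ depends on $A$, but the fatness constant does not.

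\section{Proof of Theorems~\ref{lip}, \ref{ri} and \ref{main}}

We first prove Theorem~\ref{main}. Choose an open set $G'$ with $G\Subset G'\Subset\Omega$. Let $V$ be the interior of a finite union of cubes, with $f(\overline{G'})\subset V\Subset f(\Omega)$, and let $Y$ be a cube containing the $1$-neighbourhood of $V$. The construction depends on a small $\theta>0$, which will be chosen at the end. Let $\mu$ be given by Lemma~\ref{quant}, and fix $0<t<\frac1{100}$ with $200t|V|<\mu$. For a cube $Q$ we write $Q^k=(1-kt)Q$.

\step1{Cubes on which $f$ is almost affine}
For a.e.\ $y\in V$ the point $x=f^{-1}(y)$ is a Lebesgue point of $Df$ at which $f$ has an invertible differential. Let $A(z)=y+Df(x)(z-x)$. We choose positive numbers $\gamma$, $\tau$, $\delta$, in this order, depending only on $t$ and $DA$.

The number $\gamma$ satisfies $1000\gamma|DA|<t$. It is also so small that, for $Q=Q(y,r)$, Lemma~\ref{cut} applies with $s=\gamma r$ to the cubes $Q^{28}\subset Q^{27}\subset Q^{26}$. The number $\tau$ is much smaller than $\gamma$, as specified in Step~3. The number $\delta<\tau$ is one tenth of the tolerance that (T3) gives for $\tau$ and the interior of $A^{-1}(Q(y,1)^{23})$.

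For all small $r$ the cube $Q=Q(y,r)$ satisfies
\begin{gather}
|A^{-1}f(z)-z|\leq\delta r\qquad\text{on }A^{-1}(Q),\label{near}\\
\big|\{z\in A^{-1}(Q):|Df(z)-DA|>\theta/|DA^{-1}|\}\big|\leq\theta\,|A^{-1}(Q)|.\label{leb}
\end{gather}
By Vitali's theorem there are finitely many disjoint cubes $Q_i\subset V$ of this kind that cover all of $V$ except measure $t|V|$. We denote their data by $y_i,r_i,A_i,\gamma_i,\tau_i,\delta_i$. We take $r_i<\theta$, and we take $20\gamma_ir_i$ smaller than $\eps$ and than $\dist(f^{-1}(\overline V),\partial\Omega)$. By \eqref{near}, $f$ maps $A_i^{-1}(Q_i^1)$ into $Q_i$, so these sets are disjoint. The compact set
\[
Z=\overline V\setminus\bigcup_i(Q_i^{50})^\circ
\]
has measure less than $\mu$. We fix the map $\Theta$ and the partition of $Y$ given by Lemma~\ref{quant}. Note that $\Theta(\overline V)\subset Y^\circ$.

\step2{The grid}
Let $\ell$ be a power of $2$ that is small in relation to everything chosen so far, and put
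\[
s(x)=\max\Big\{\ell,\ \max_i\Big(\gamma_ir_i-\tfrac1{50}\dist\big(x,A_i^{-1}(Q_i^{23})\big)\Big)\Big\}.
\]
Then $s=\gamma_ir_i$ on $A_i^{-1}(Q_i^{23})$, and $s=\ell$ outside the sets $A_i^{-1}(Q_i^{22})$. Let $K$ be the part of $K(s)$ in the dyadic cubes that meet $f^{-1}(\overline V)$. Let $U_i$ be the union of the dyadic cubes that meet $A_i^{-1}(Q_i^{21})$. Outside the sets $U_i$, the triangulation $K(s)$ coincides with $K(\ell)$.

By \eqref{near} and the divergence theorem, the mean of $Df$ over $B(x,3s(x))$ differs from $DA_i$ by at most $C|DA_i|\delta_i/\gamma_i$ when $x\in A_i^{-1}(Q_i^{23})$. Hence
\begin{equation}\label{A}
|DA_i|\leq2m_3\qquad\text{on }A_i^{-1}(Q_i^{23}).
\end{equation}
Since $f$ is injective, $m_3$ has a positive lower bound on $|K|$. So sufficiently small errors can be absorbed into bounds of the form $Cm_3$.

\step3{A PL embedding with short edges}
Apply Lemma~\ref{grid}, calling free the vertices outside the sets $A_i^{-1}(Q_i^{25})$. Then $\Psi$ is the identity near $A_i^{-1}(Q_i^{26})$. Lemma~\ref{tame} gives a PL embedding $H$ with
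\begin{equation}\label{edges}
\len H(e)\leq Cs(x)m_3(x)\qquad\text{for $x$ in the tetrahedra containing }e,
\end{equation}
for all edges $e$ with free ends. We take $|H-f\circ\Psi|$ smaller than $\ell$ and than all $\delta_ir_i/|DA_i^{-1}|$. We now modify $H$ over each $Q_i$, and drop the index $i$.

Consider the function that is affine on simplices, equals $1$ at the vertices in $A^{-1}(Q^{24})$ and equals $0$ at the others. Let $E$ be the set where it is at least $\frac12$. On $A^{-1}(Q^{23})$ the embedding $\Psi^{-1}A^{-1}H$ is within $4\delta r$ of the identity. By (T3) we may change $H$ so that $H=A\Psi$ on $E$, leaving it unchanged outside the $\tau r$-neighbourhood of $E$, and so that $|H-A\Psi|\leq C|DA|\tau r$. The map is unchanged near the boundary of $A^{-1}(Q^{23})$, so it remains an embedding.

On the parts of edges in $E$ the length is controlled by \eqref{A}. An edge meets the rest of the $\tau r$-neighbourhood of $E$ within an arc of length at most $C\tau r$. The image of this arc may be long, but its diameter is at most $C|DA|\tau r$. The number of such arcs is bounded in terms of $\gamma$ and $DA$. Enclose their images in cubes, and merge cubes until their doubles are disjoint. If $\tau$ was chosen small enough, the doubles have diameter less than $\gamma|DA|r$ and lie in $Q^{23}\setminus Q^{25}$. Compose $H$ with contractions of these cubes. This makes the uncontrolled lengths as small as we wish, and multiplies the others by at most $C$.

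Finally apply Lemma~\ref{cut} to obtain a block $B$ between $Q^{27}$ and $Q^{26}$ whose preimage is a subcomplex. We have $H=A$ on $A^{-1}(Q^{26})$, and \eqref{edges} now holds for all edges. Each tetrahedron in $U$ has an image of diameter less than $tr$ that lies in the interior of $Q^{20}$.

\step4{The first use of the extension theorem}
We still drop the index $i$. Consider the frame formed by the single cube $Q^{20}$, the three sides of $Q^{28}$ as the sets $I_a$, the inner cube $Q^{27}$ and the block $B$. Outside $B$ the three tubes are at distance at least $tr$ from each other. So we can apply Theorem~\ref{ext}, calling active the tetrahedra of $U$ that are not mapped into $B$. We obtain $\phi$ and $\tilde H$.

Normalise $\phi$ by $\phi(y_i)=y_i$. If the thinning is slight, $\phi$ changes each coordinate by at most $9tr$ on $Q^{20}$. Let $\chi$ be one half of the distance, in the maximum norm, from $Q^{50}\cup(\R^3\setminus Q)$. For $0\leq\kappa<1$ put $\phi^\kappa=(1-\kappa)\phi+\kappa\id$, and define $\Phi^\kappa$ by taking medians:
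\[
\Phi^\kappa_a(y)=\med\big\{y_a-\chi(y),\ \phi_a^\kappa(y_a),\ y_a+\chi(y)\big\},\qquad a=1,2,3.
\]
This map is PL and $C$-Lipschitz. It is the identity on $Q^{50}$ and outside $Q$. It equals $\phi^\kappa$ on $Q^{20}\setminus Q^{30}$, where $\chi\geq10tr$. For $\kappa>0$ it is a homeomorphism. Indeed, if $y_a-y_a'=|y-y'|_\infty>0$, then each of the three entries of the $a$-th median is larger at $y$ than at $y'$.

We do this for every $i$, and let $H^\kappa$ be the resulting map $\Phi^\kappa\circ\tilde H$. For small $\ell$ the image of a simplex meets at most one $Q_i$, so these changes do not interact. The following holds for small $\kappa\geq0$.
\begin{enumerate}[(P1)]
\item $H^\kappa=A_i$ on $A_i^{-1}(Q_i^{50})$.
\item $|DH^\kappa|\leq Cm_3$ on $U_i$.
\item The edges outside the sets $U_i$ satisfy \eqref{edges} with $H^\kappa$ in place of $H$.
\item There is a finite union of segments $\Gamma\subset Z$ such that each tetrahedron $\sigma$ of $K(\ell)$ in $|K|$ satisfies $H^0(\sigma)\subset\Gamma\cup S_\sigma$, where $\max_\sigma\diam S_\sigma\to0$ as $\ell\to0$.
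\end{enumerate}
Property (P1) follows from part (i) of Theorem~\ref{ext}. Property (P2) follows from \eqref{key} and \eqref{edges} on the active tetrahedra, and from \eqref{A} on the preimages of the blocks. Property (P3) follows from parts (iii) and (iv).

For tetrahedra outside the sets $U_i$, (P4) follows from part (iv) and the uniform continuity of $f$. The segments given there lie on the boundary of $\phi(Q_i^{20})$, and hence in $Z$. For tetrahedra in $U_i$, (P4) follows from (P2), because
\[
\ell\,m_3(x)\leq C\,\frac{\ell}{s(x)}\,\|Df\|_{L^3(B(x,3s(x)))}.
\]
The right-hand side is uniformly small, both where $s\geq\sqrt\ell$ and where $\ell\leq s<\sqrt\ell$.

\step5{The second use of the extension theorem}
We now use the partition of $Y$ from Step~1, with $\lambda=1-4\theta$, $\lambda'=1-3\theta$, $\lambda''=1-2\theta$. The sets $I_a$ are the projections of $\bigcup\lambda Q$.

For a cube $Q$ of the partition, $\Theta^{-1}((1-\theta)Q)$ misses $Z$. So it either misses $\overline V$ or lies in some $Q_i^{50}$. In the first case we take $\lambda''Q$ as the block. In the second case $\Theta\circ H^\kappa$ is affine over $(1-\theta)Q$, by (P1), and this affine map does not depend on $\ell$ or $\kappa$. For small $\ell$, Lemma~\ref{cut} applied to $K(\ell)$ provides a block whose preimage is a subcomplex. Let $K'$ consist of the tetrahedra of the modified $K(\ell)$ that meet $\overline{G'}$. For small $\ell$ we have $H^\kappa(|K'|)\subset V$.

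The set $\Theta(\Gamma)$ misses the blocks. Apply Lemma~\ref{clear} to it, and call the resulting map $\rho'$. Then $\rho'\Theta(\Gamma)$ is at a positive distance from the thinned tubes. Outside the blocks, the distance between different tubes has a positive lower bound independent of $\ell$. By (P4) we can fix first $\ell$ and then $\kappa>0$ so small that the embedding $\rho'\Theta H^\kappa$ maps each tetrahedron of $K'$ outside the preimages of the blocks to a set that meets at most one tube.

Call all these tetrahedra active and apply Theorem~\ref{ext} to $\rho'\Theta H^\kappa$. We obtain a new staircase map $\phi$, normalised to fix the centre of $Y$, and a new embedding $\tilde H$. For a small $\kappa'>0$ put
\[
\hat F=\big((1-\kappa')\phi+\kappa'\id\big)\circ\tilde H.
\]
This is a PL embedding. By (P2) and (P3), the edges of a tetrahedron of $K'$ containing $x$ have length at most $C\ell\,m_6(x)$ under $\rho'\Theta H^\kappa$. So \eqref{key} on the active tetrahedra, and \eqref{A} on the others, give
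\begin{equation}\label{hat}
|D\hat F|\leq Cm_6\qquad\text{a.e.\ on }G'.
\end{equation}

\step6{Convergence as $\theta\to0$}
Let $R$ be the preimage under $\Theta$ of the part of the final set $I_1\times I_2\times I_3$ that lies in the cubes where the ratio in Lemma~\ref{quant}(iii) is within $2\theta$ of $1$. We take the thinnings so slight that $|R|\geq(1-C\theta)|Y|$. Since $R$ lies in the $\theta$-neighbourhood of $Y$,
\begin{equation}\label{R}
|V\setminus R|\leq C\theta|Y|.
\end{equation}
The set $R\cap V$ lies in $\bigcup Q_i^{50}$. On $R_i=A_i^{-1}(R\cap Q_i)$ we have $\tilde H=\Theta A_i$. Therefore
\begin{equation}\label{onR}
|\hat F-f|\leq C\theta\diam Y\quad\text{on }R_i,\qquad |D\hat F-DA_i|\leq C\theta|DA_i|\quad\text{a.e.\ on }R_i.
\end{equation}

By \eqref{R} and the uniform continuity of $f^{-1}$ on $\overline V$, the largest distance of a point of $G$ from $\bigcup R_i$ tends to zero with $\theta$. By \eqref{hat} and \eqref{aver}, the maps $\hat F$ have a common bound on $\int_{G'}|D\hat F|^3$, so they are equicontinuous near $\overline G$. Now \eqref{onR} shows that $\hat F\to f$ uniformly on $G$.

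Remove from each $R_i$ the set in \eqref{leb}, and let $R^*$ be the union of what remains. A.e.\ on $R^*$ we have $|D\hat F-Df|\leq C\theta|Df|$, and $|J_f|\geq(1-\theta)^3|\det DA_i|$ on $R^*\cap R_i$. By \eqref{leb} and \eqref{R},
\[
\int_{R^*}|J_f|\geq|V|-C\theta|Y|.
\]
Both $R^*$ and $G$ lie in $f^{-1}(V)$, where $|J_f|$ has integral $|V|$. Hence $\int_{G\setminus R^*}|J_f|\leq C\theta|Y|$. It follows that $D\hat F\to Df$ in measure on $G\cap\{J_f\neq0\}$.

\step7{Smoothing}
Fix a sufficiently small $\theta$ and apply Lemma~\ref{smooth} to $\hat F$, with a parameter much smaller than $\ell$ and $\eps$. By Step~6, the resulting diffeomorphism $F$ satisfies \eqref{meas} and $\|F-f\|_{L^\infty(G)}<\eps$. By \eqref{hat} it satisfies $|DF|\leq Cm_{10}$. This is \eqref{point} with $\varrho=10s$, and Theorem~\ref{main} is proved.

\step8{Proof of Theorems~\ref{lip} and \ref{ri}}
Let $G\Subset\Omega$, and let $f_k$ be given by Theorem~\ref{main} with $\eps_k\to0$. Theorem~\ref{lip} for $G$ is immediate from \eqref{point}.

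In the situation of Theorem~\ref{ri}, \eqref{point} shows that $Df_k\to0$ at the Lebesgue points of $Df$ at which $Df=0$. Since $f$ has finite distortion, this and \eqref{meas} give $Df_k\to Df$ in measure on $G$. By \eqref{point} and \eqref{aver}, for $E\subset G$ and $N>0$,
\[
\|Df_k\,\chi_E\|_X\leq CN\|\chi_E\|_X+C\|Df\,\chi_{\{|Df|>N\}}\|_X.
\]
As the norm is absolutely continuous, the left-hand side tends to zero with $|E|$, uniformly in $k$. Apply this with $E=\{|Df_k-Df|>\delta\}$ and let $\delta\to0$. We obtain $\|(Df_k-Df)\chi_G\|_X\to0$.

Finally, let $\Omega$ be a bounded Lipschitz domain. The flow of a smooth vector field that is transverse to $\partial\Omega$ and points inwards gives diffeomorphisms $\psi_j$ with $\psi_j(\overline\Omega)\subset\Omega$ and $\psi_j\to\id$ in $C^1$. In Theorem~\ref{lip} we have $f\circ\psi_j\to f$ uniformly on $\Omega$. In Theorem~\ref{ri} the convergence is locally uniform and $D(f\circ\psi_j)\to Df$ in $X(\Omega)$, because composition with $\psi_j$ is uniformly bounded on $X$ and $C(\overline\Omega)$ is dense in $X$. It remains to approximate $f$ on $\psi_j(\Omega)\Subset\Omega$, to compose with $\psi_j$, and to take a diagonal sequence. \qed

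\end{document}
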